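\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,geometry,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbf G}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\fr}{\mathfrak}
\title{On Hilbert's fifth problem for monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all connected finite-dimensional topological monoids up to homotopy, assuming no differentiability, compactness or cancellation. If the fundamental group is finitely generated, such a monoid has the classifying space of a compact connected Lie group. In general one gets a telescope of finite coverings of compact connected Lie groups, and every such telescope comes from a monoid on a manifold. Consequently no exotic finite loop space has a model which is both finite-dimensional and strictly associative. The main step attaches a Lie group to every simply connected finite-dimensional semigroup.
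\end{abstract}

\section{Introduction}

\paragraph*{Motivation}
Smooth actions of the monoid $(\R,\cdot)$ are the same thing as graded bundles \cite{GR}. J\'o\'zwikowski and Rotkiewicz \cite{JR} asked what geometry belongs to other monoids. They treated complex numbers, second jets and $2\times2$ matrices, and set the general case aside as out of reach. Behind their question lies a more basic one: which monoids live on manifolds?

For groups this is Hilbert's fifth problem. A connected group on a manifold is a Lie group, so its homotopy type and its bundles are those of a compact Lie group. For monoids no such statement can hold up to isomorphism, since translations may fold and collapse. One can still ask for it up to homotopy.

There are many candidates for a counterexample. The Hilton--Roitberg manifold is a loop space and is not homotopy equivalent to a Lie group \cite{HR,St}. The sphere $S^3$ has uncountably many loop structures \cite{Re}. Some finite loop spaces differ from all Lie groups even rationally \cite{ABGP}. Each of these has a model which is a closed manifold \cite{BKNP}, and another which is a strictly associative monoid. We show that no model is both finite-dimensional and strictly associative.

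\paragraph*{Goals}
We answer two questions.
\begin{enumerate}
\item[(Q1)] What remains of Lie theory for a continuous associative multiplication on a finite-dimensional space?
\item[(Q2)] Which loop spaces are represented by connected monoids on manifolds?
\end{enumerate}

\paragraph*{Main results}
\begin{itemize}
\item Theorem~\ref{thm:lie} concerns (Q1). For every simply connected finite-dimensional semigroup $S$ there are $w\in S$ and a continuous map $\varphi$ to a Lie group with $\varphi(xwy)=\varphi(x)\varphi(y)$. This map has a local section, and it collapses exactly those Peano continua which the multiplication $(x,y)\mapsto xwy$ can collapse.
\item Theorems~\ref{thm:main} and~\ref{thm:real} answer (Q2). The classifying spaces of connected finite-dimensional monoids are exactly the telescopes of sequences $BG_1\to BG_2\to\cdots$ induced by finite coverings of compact connected Lie groups. All of them occur for monoids on manifolds. When the fundamental group of the monoid is finitely generated, one Lie group suffices.
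\item Corollary~\ref{cor:loop} characterizes compact connected Lie groups as the connected finite loop spaces that have a finite-dimensional strictly associative model.
\end{itemize}

\paragraph*{Literature}
Wallace \cite{Wa} proved that a monoid on a closed connected manifold is a group. A compact connected monoid has the \v Cech cohomology of a compact group \cite{HM}. On a noncompact manifold the units form an open Lie group \cite{MS}, but this group need not carry the homotopy type, as $(\mathbb C,\cdot)$ shows.

The closest results on (Q1) are due to Brown and Houston \cite{BH} and to Hofmann and Weiss \cite{HW}, who attached a Lie group to every \emph{cancellative} semigroup on a connected manifold; see the survey \cite{Ho}. The closest result on (Q2) known to us is that of San Martin and Santana \cite{SS}, who identified the homotopy type of Lie semigroups with interior in semisimple Lie groups.

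The idea that a bound on dimension forces nearby translates to meet goes back to Gleason and Palais \cite{GP}. Lemma~\ref{lem:lift} is a relative of Browder's theorem on continua of fixed points \cite{Bro}. Lemma~\ref{lem:path} is a parametrized form of a controllability argument (cf.\ \cite{DS}), and the Weyl group argument in Section~\ref{sec:cell} is modelled on the parabolic type of a semigroup \cite{ST}. We use the solution of Hilbert's fifth problem for groups and for local groups \cite{MZ,Gl,DG}.

\paragraph*{Organization of the paper}
Section~\ref{sec:prel} contains a lifting lemma from dimension theory. Section~\ref{sec:lie} constructs the Lie group, and Section~\ref{sec:cell} locates the image of the semigroup in it. Section~\ref{sec:main} gives the classification.

\section{Preliminaries}\label{sec:prel}

\paragraph*{Conventions}
A \emph{finite-dimensional space} is a CW complex or a metrizable ANR of finite dimension, for instance a manifold. Its covering spaces are of the same kind and its compact subsets are metrizable. A map on it is continuous if it is continuous on each Peano continuum. Products are compactly generated, and multiplications are only assumed continuous.

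A \emph{compactum} is a compact metrizable space. A \emph{continuum} is a connected compactum, and it is \emph{Peano} if it is locally connected. Peano continua are closed under finite products, Hausdorff images and finite unions with a common point. Their points have arbitrarily small Peano neighbourhoods. A \emph{germ} means the germ of a continuous map at the base point of a Peano continuum.

Two topological semigroups are \emph{equivalent} if they are joined by a zigzag of homomorphisms which are weak homotopy equivalences. Their classifying spaces (fat realizations of the nerves) are then weakly equivalent.

\paragraph*{The rank of a map}
We use sheaves of $\mathbb F_2$-vector spaces on compacta, and the following standard facts \cite{Bre}. Cohomology vanishes above the dimension and commutes with filtered colimits of sheaves. A class vanishing on a closed set vanishes on a neighbourhood of it. The stalks of higher direct images are the cohomology groups of the fibres.

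\begin{definition}
The \emph{rank} $\rk f$ of a map $f:V\to Z$ of compacta is the supremum of those $q$ for which $f^*:H^q(Z;\mathcal F)\to H^q(V;f^*\mathcal F)$ is nonzero for some sheaf $\mathcal F$. The \emph{local rank} of $f$ at a point is the least rank of its restrictions to compact neighbourhoods of that point.
\end{definition}

Clearly $\rk f\le\dim Z$, and composition on either side does not increase the rank.

If $p:Z\to Z'$ has totally disconnected fibres, then $\rk(pf)=\rk f$. Indeed, the higher direct images vanish, so every class in $H^q(Z;\mathcal F)$ comes from $H^q(Z';p_*\mathcal F)$ by pullback followed by $p^*p_*\mathcal F\to\mathcal F$. In particular, the rank does not change when the target is enlarged. It also does not change when $f$ is replaced by its \emph{monotone factor}, the quotient map onto the compactum of components of fibres of $f$.

\paragraph*{Lifting continua}
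The next lemma says that if a deformation creates no new rank, then some value persists through the whole deformation.

\begin{lemma}\label{lem:lift}
Let $f:V\to Z$ be a map of nonempty compacta of finite rank $r$. There is $\varepsilon>0$ with the following property. Let $\Gamma$ be a continuum, and let $F:\Gamma\times V\to Y$ and $p:Y\to Z$ be maps of compacta with
\[
\rk F\le r,\qquad d\big(pF(\gamma,x),f(x)\big)\le\varepsilon\quad\text{for all }\gamma,x.
\]
Then $F$ is constant on some continuum in $\Gamma\times V$ which projects onto $\Gamma$.
\end{lemma}

\begin{proof}
Take $\omega\in H^r(Z;\mathcal F)$ with $f^*\omega\ne0$. Let $\Delta_\varepsilon=\{(z,z'):d(z,z')\le\varepsilon\}$, with projections $\pi_1,\pi_2$, and put $\mathcal F_\varepsilon=\pi_{1*}\pi_2^*\mathcal F$. The stalk of $\mathcal F_\varepsilon$ at $z$ consists of the sections of $\mathcal F$ over the closed $\varepsilon$-ball around $z$. Hence $\mathcal F$ is the colimit of the $\mathcal F_\varepsilon$ as $\varepsilon\to0$, and $\omega$ comes from some $\omega_\varepsilon\in H^r(Z;\mathcal F_\varepsilon)$.

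The morphism $\pi_1^*\mathcal F_\varepsilon\to\pi_2^*\mathcal F$ sends $\pi_1^*\omega_\varepsilon$ to a class which agrees with $\pi_2^*\omega$ on the diagonal. After decreasing $\varepsilon$, the two agree on $\Delta_\varepsilon$. Given $F$ and $p$, put $\mathcal G=p^*\mathcal F_\varepsilon$ and $\eta=p^*\omega_\varepsilon$. Pulling back by $(pF,f\pr):\Gamma\times V\to\Delta_\varepsilon$ gives a morphism
\begin{equation}\label{eq:mor}
F^*\mathcal G\longrightarrow\pr^*f^*\mathcal F\quad\text{which sends}\quad F^*\eta\longmapsto\pr^*f^*\omega .
\end{equation}

Replace $F$ by its monotone factor. It now suffices to show that the closed sets $A_\gamma=F(\{\gamma\}\times V)$ have a common point. Suppose instead that $A_{\gamma_1}\cap\dots\cap A_{\gamma_n}=\emptyset$. Let $\mathcal G_i$ be the extension by zero of the restriction of $\mathcal G$ to $Y\setminus A_{\gamma_i}$. There is an exact sequence
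\[
0\to\mathcal K\to\textstyle\bigoplus_i\mathcal G_i\to\mathcal G\to0 .
\]
The coboundary of $\eta$ has degree $r+1$, so $F^*$ annihilates it. Hence $F^*\eta$ is a sum of classes coming from the sheaves $F^*\mathcal G_i$. By \eqref{eq:mor} we get $\pr^*f^*\omega=\sum_i\eta_i$, where $\eta_i$ vanishes on $\{\gamma_i\}\times V$.

The restriction of $\eta_i$ to $\{\gamma\}\times V$, viewed in $H^r(V;f^*\mathcal F)$, is locally constant in $\gamma$. As $\Gamma$ is connected, it is always zero. Thus $f^*\omega=0$, a contradiction.
\end{proof}

\section{On the Lie group of a finite-dimensional semigroup}\label{sec:lie}

Throughout this section $S$ is a simply connected topological semigroup of finite dimension $D$. It need not have an identity.

\begin{theorem}\label{thm:lie}
There exist $w\in S$, a simply connected Lie group $L$ of dimension at most $D$, and a continuous map $\varphi:S\to L$ with the following properties, where $x\circ y:=xwy$.
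\begin{enumerate}[(a)]
\item $\varphi(x\circ y)=\varphi(x)\varphi(y)$.
\item $\varphi$ has a continuous section over a nonempty open subset of $L$.
\item A Peano continuum $C\subset S$ lies in a fibre of $\varphi$ if and only if $a\circ C\circ b$ is a point for some $a,b\in S$.
\end{enumerate}
\end{theorem}

We first show that nearby elements have common multiples. This lets us form a group from infinitesimal perturbations of an infinite word. We then identify that group with the infinitesimal part of a Lie group, remove the dependence on the word, and integrate.

\paragraph*{Common multiples}

\begin{lemma}\label{lem:ore}
There is $u_0\in S$ with the following properties.
\begin{enumerate}[(i)]
\item For each pointed Peano continuum $(Y,y_0)$ in $S$ there is another, $(X,x_0)$, such that for every neighbourhood $V$ of $x_0$ in $X$ the sets $u_0yV$, with $y$ in a suitable neighbourhood of $y_0$, have a common point.
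\item If $C\subset S$ is a Peano continuum and $uu_0C$ is a point for some $u$, then $u_0Cv$ is a point for some $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in S$ let $r(s)\le D$ be the greatest local rank of $x\mapsto sx$ on a pointed Peano continuum in $S$. Choose $u_0$ with $r=r(u_0)$ minimal. For any pointed Peano continua $Y,X\subset S$, the map $F(y,x)=u_0yx$ has local rank at most $r$, since it factors through $YX$.

(i) Choose $(X,x_0)$ on which $f(x)=u_0y_0x$ has local rank at least $r$. Apply Lemma~\ref{lem:lift} with $p=\mathrm{id}$, a small compact neighbourhood $V$ of $x_0$, and a sufficiently small Peano neighbourhood $\Gamma$ of $y_0$.

(ii) Let $uu_0C=\{s\}$, and choose $(X,x_0)$ on which $f(x)=sx$ has local rank at least $r$. Each $c\in C$ has a Peano neighbourhood $\Gamma$ such that $\rk F\le r$ on $\Gamma\times V$ for all small $V$. Let $p$ be left multiplication by $u$, so that $pF=f\pr$ exactly. Lemma~\ref{lem:lift} shows that $u_0cV$ meets $u_0c'V$ for all $c'\in\Gamma$. Shrinking $V$ gives $u_0cx_0=u_0c'x_0$. Thus $c\mapsto u_0cx_0$ is locally constant, hence constant.
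\end{proof}

Let $v_0$ be given by the mirror image of this lemma, and put
\[
w=v_0u_0,\qquad x\circ y=xwy,\qquad \bar x=u_0xv_0 .
\]
Then $\overline{x\circ y}=\bar x\bar y$, and $a\circ x\circ b$ depends on $x$ only through $\bar x$. Applying (i) to $Yw$, we find for each $(Y,y_0)$ an $(X,x_0)$ such that
\begin{equation}\label{eq:ore}
\text{for every neighbourhood $V$ of $x_0$, the sets $\bar y\bar V$ with $y$ near $y_0$ have a common point.}
\end{equation}
Here $\bar V=\{\bar x:x\in V\}$. The mirror statement holds as well.

Call a Peano continuum $C\subset S$ \emph{null} if $a\circ C\circ b$ is a point for some $a,b$. Call a germ into $S$ \emph{null} if it maps some Peano neighbourhood of the base point onto a null continuum.

\begin{lemma}\label{lem:null}
For any $c,d\in S$, a Peano continuum $C$ is null if and only if $c\circ C\circ d$ is null. If every point of $C$ has a null neighbourhood, then $C$ is null.
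\end{lemma}

\begin{proof}
Let $C$ be null. By Lemma~\ref{lem:ore}(ii), $u_0Cv_0v$ is a point for some $v$, and so is $(wcwC)v_0v$. By the mirror statement, $uwcwCv_0$ is a point for some $u$. Hence $c\circ C\circ d$ is null. The converse is clear. It follows that finitely many null continua can be collapsed one after another, which proves the last assertion.
\end{proof}

\paragraph*{Infinitesimal perturbations of a word}
Fix germs $F_1,\dots,F_n$ into $S$, with base values $s_1,\dots,s_n$. We extend these values to a word $(s_i)_{i\in\mathbb Z}$ and write $s_{ij}=s_{i+1}\circ\dots\circ s_j$ for $i<j$. For each \emph{window} $(i,j)$ we also choose a countable family of Peano continua in $S$, pointed at $s_{ij}$ and called \emph{admissible}.

The families are to contain the points $s_{ij}$ and the images of representatives of the $F_i$. They are to be closed under finite unions and under products in adjacent windows. Finally, each $Y$ admissible in $(i,j)$ is to satisfy the following conditions and their mirror images.
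\begin{enumerate}
\item[(R1)] Some $X$, admissible in a window $(j,k)$, satisfies \eqref{eq:ore}.
\item[(R2)] Some $X$, admissible in a window $(j,k)$, satisfies $\bar s_{ik}\in\bar y\bar X$ for all $y\in Y$ near $s_{ij}$.
\end{enumerate}
Only countably many requirements arise, and we meet them one at a time. Suppose the word currently ends with $s_m$. Apply \eqref{eq:ore} to $Y\circ s_{jm}$, obtaining $(X',x_0)$, and declare $s_{jm}\circ X'$ admissible in $(j,m+1)$. (Omit $s_{jm}$ if $j=m$.) For (R1) put $s_{m+1}=x_0$. For (R2) choose $s_{m+1}\in X'$ so that $\bar s_{im}\bar s_{m+1}$ is the common point for $V=X'$.

Fix a nonprincipal ultrafilter on $\mathbb N$. The \emph{monad} $\mu Y$ of a pointed metrizable space is the set of sequences converging to the base point along the ultrafilter, modulo equality almost everywhere. A property holds throughout $\mu Y$ exactly when it holds on a neighbourhood of the base point.

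\begin{lemma}\label{lem:group}
There are a group $\G$ and compatible, jointly surjective maps $\theta:\mu Y\to\G$, defined for admissible $Y$, with the following properties.
\begin{enumerate}[(i)]
\item $\theta(s_{ij})=1$, and $\theta(y\circ z)=\theta(y)\theta(z)$ for adjacent windows.
\item For $y,y'$ in the window $(i,j)$, we have $\theta(y)=\theta(y')$ if and only if $s_{hi}\circ y\circ s_{jk}=s_{hi}\circ y'\circ s_{jk}$ for some $h,k$.
\item If pointed maps $f,f'$ from a compactum $Z$ to $Y$ satisfy $\theta f=\theta f'$ on $\mu Z$, then $s_{hi}\circ f\circ s_{jk}=s_{hi}\circ f'\circ s_{jk}$ near the base point, for some $h,k$.
\item For each admissible $Y$ there is a germ $\delta$ from $Y\times Y$ to an admissible continuum with $\theta(\delta(z,y))=\theta(z)\theta(y)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a category with objects $\mathbb Z$. Its non-identity arrows $i\to j$ are the elements $\bar y$ of the ultrapower of $S$, with $y\in\mu Y$ and $Y$ admissible in $(i,j)$. Composition is multiplication. By (R1), two arrows with the same source have a common right multiple. Likewise, two arrows with the same target have a common left multiple.

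Identify parallel arrows $\alpha,\alpha'$ if $p\alpha q=p\alpha'q$ for some arrows $p,q$. Common multiples show that this is a congruence, and the quotient is cancellative. By Ore's theorem \cite[Ch.~I]{GZ}, a cancellative category with common multiples embeds in its groupoid of fractions. Use the arrows $\bar s_{ij}$ to identify all objects of this groupoid. We get maps $\theta$ into a group, satisfying (i).

By (R2) and its mirror image, $p$ and $q$ can be multiplied, in the ultrapower, into arrows of the form $\bar s_{hi}$ and $\bar s_{jk}$. One more letter on each side removes the bars. This proves (ii).

If (iii) failed, we could choose $z_l\in Z$, converging to the base point, such that $f(z_l)$ and $f'(z_l)$ stay distinct after $l$ letters are added on each side. This sequence contradicts (ii).

For (iv), take $X$ from (R2). Consider the compact set of triples $(z,y,d)$ in which $z,y$ lie in a small compact neighbourhood of $s_{ij}$ in $Y$, and
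\[
d=s_i\circ z\circ x\circ s_{k+1}\quad\text{for some $x\in X$ with $\bar y\bar x=\bar s_{ik}$.}
\]
There is a triple over each $(z,y)$. Over the base point the only value is $d=s_{i-1,k+1}$.

For a triple in the monad, choose arrows $\bar p,\bar p'$ with $\bar p\bar s_i\bar y=\bar p'\bar s_i\bar z$. Multiplying by $\bar x\bar s_{k+1}$ gives $\bar p\bar s_{i-1,k+1}=\bar p'\bar d$. Therefore
\[
\theta(d)=\theta(p')^{-1}\theta(p)=\theta(z)\theta(y)^{-1}.
\]
Apply (iii) to the compactum of pairs of triples over the same $(z,y)$. After finitely many letters are added, $d$ becomes a function of $(z,y)$ near the base point. It has compact graph, so it is continuous. This proves (iv), and shows that the values of $\theta$ form a group $\G$.
\end{proof}

Choose a cofinal sequence of admissible continua
\[
X_0\to X_1\to X_2\to\cdots,
\]
where the maps add letters on both sides. Denote all base points by $e$. Then $\G=\operatorname{colim}\mu X_k$. We write $x=_ly$, and say that $x,y$ are \emph{equal at stage $l$}, if their images in $X_l$ agree.

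After passing to a subsequence, multiplication and inversion are given by germs $X_k\times X_k\to X_{k+1}$ and $X_k\to X_{k+1}$, compatible with the transition maps. Until Lemma~\ref{lem:liemonad} is proved, juxtaposition refers to these germs. Lemma~\ref{lem:group}(iii), applied to closed sets defined by equations, gives the following principle.
\begin{enumerate}
\item[(U)] An implication between finitely many equations which holds in $\G$ also holds near $e$, provided that the premises are read at prescribed stages and the conclusion at a sufficiently late stage.
\end{enumerate}
The minimum over $l$ of the local rank of $X_k\to X_l$ is nondecreasing in $k$ and at most $D$. Discarding initial terms, we assume that it has a constant value $r$.

\paragraph*{A locally compact local group}
Equality in $\G$ is only a countable union of closed relations, and equality at a fixed stage need not be preserved by translations. The next lemma overcomes this. Its point is that $m'$ does not depend on $l$, and $N$ does not depend on $V$. We let a pair $(x,x')\in X_0\times X_0$ near $(e,e)$ stand for its \emph{value} $xx'^{-1}\in X_1$.

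\begin{lemma}\label{lem:LP}
For each $m\ge1$ there is $m'\ge m$ with the following property. For each $l\ge m'$ there is a neighbourhood $N$ of $e$ in $X_m$, and for each sufficiently small compact neighbourhood $V$ of $e$ in $X_0$ there is an open neighbourhood $O$ of $e$ in $X_l$, such that the following holds. If $\Gamma\subset N$ is a continuum through $e$ with image in $O$, then some continuum $\Gamma'\subset V\times V$ meeting the diagonal has the same image in $X_{m'}$ as $\Gamma$.
\end{lemma}

\begin{proof}
Choose $j$ so that $F:X_m\times X_0\to X_j$, $F(\gamma,x)=\gamma^{-1}x$, has local rank at most $r$ and $F(e,x)=_jx$. By (U), choose $m'$, and then for given $l$ a stage $l'\ge j$, so that
\[
\gamma^{-1}x=_jx'\ \Rightarrow\ \gamma=_{m'}xx'^{-1},\qquad\quad
\gamma=_le\ \Rightarrow\ \gamma^{-1}x=_{l'}x .
\]
Take compact $N$ and $V$ on which these statements and the rank bound hold.

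The transition map $f:V\to X_{l'}$ has rank at least $r$. Let $\varepsilon$ be given by Lemma~\ref{lem:lift}. By compactness there is $O$ such that $F(\gamma,\cdot)$ is $\varepsilon$-close to $f$ at stage $l'$ whenever $\gamma\in N$ has image in $O$.

Hence $F$ is constant on a continuum $\Lambda\subset\Gamma\times V$ projecting onto $\Gamma$. Pick $(e,x')\in\Lambda$. Then $\gamma^{-1}x=_jx'$ on $\Lambda$, and $\Gamma'=\{(x,x'):(\gamma,x)\in\Lambda\}$ is as required.
\end{proof}

Taking for $\Gamma$ a small neighbourhood of $e$, and respectively letting $V$ shrink to $e$, we obtain two consequences.
\begin{enumerate}
\item[(A)] Every element of $\mu X_m$ is equal at stage $m'$ to an element of $\mu X_1$.
\item[(B)] For each $l$, every sufficiently small continuum through $e$ in $X_m$ which is a point at stage $l$ is a point at stage $m'$.
\end{enumerate}

\begin{lemma}\label{lem:local}
For each $k\ge1$ there are $l>k$, a locally compact, locally connected local group $H$, and germs $\Theta:X_k\to H$, $\sigma:H\to X_l$ whose composite is the transition map. They satisfy $\mu H=\Theta(\mu X_1)$ and, near $e$,
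\[
\sigma\big(\Theta(g)\Theta(h)\big)=_lgh\quad(g,h\in X_k),\qquad
\Theta(gh)=\Theta(g)\Theta(h)\quad(g,h\in X_{k-1}).
\]
\end{lemma}

\begin{proof}
Choose $m$ so that group words of length at most $6$ in letters from $X_k$ are defined near $e$ at stage $m$, and the group identities between them hold there. Let $m'$ be given by Lemma~\ref{lem:LP}.

We shall use finitely many rewritings of words. Each either applies a group identity, or replaces a letter from $X_m$ by one equal to it at stage $m'$. By (U), choose $l\ge m'$ so that all of them are valid near $e$ at stage $l$. Take $N$, a sufficiently small $V$, and $O$ from Lemma~\ref{lem:LP}. Choose open neighbourhoods $O'\Subset O''\Subset O$ of $e$.

Let $\mathcal W$ be the union of all continua in $V\times V$ which meet the diagonal and whose values at stage $l$ lie in $O$. For a word $g$ in letters near $e$, define
\[
\Theta(g):\mathcal W\to X_l/(X_l\setminus O'),\qquad \xi\mapsto[g\xi].
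\]
It depends continuously on the letters in the uniform metric. Evaluation at $(e,e)$ recovers $g$ at stage $l$; this will be $\sigma$. Write $g\sim g'$ if $\Theta(g)=\Theta(g')$.

\emph{Step 1: $\mathcal W$ is invariant.} Let $N_1$ be a sufficiently small Peano neighbourhood of $e$ in $X_1$. We claim that if $\xi\in\mathcal W$ has value in $O''$ and $h\in N_1$, then $h\xi=_{m'}\xi'$ for some $\xi'\in\mathcal W$.

Let $\Gamma\subset X_m$ be the union of $N_1\xi$ and the values of a continuum witnessing $\xi\in\mathcal W$. This is a continuum in $N$ through $e$, with image in $O$. The continuum $\Gamma'$ of Lemma~\ref{lem:LP} then lies in $\mathcal W$, and it contains the required $\xi'$.

\emph{Step 2: for $g,g',h\in X_m$ near $e$, $g\sim g'$ implies $gh\sim g'h$.} By (A) we may assume $h\in N_1$. Let $\xi\in\mathcal W$. If its value is outside $O''$, then $gh\xi$ and $g'h\xi$ both lie outside $O'$. Otherwise Step~1 gives $[gh\xi]=[g\xi']=[g'\xi']=[g'h\xi]$.

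\emph{Step 3: for $g,g',h\in X_k$ near $e$, $g\sim g'$ implies $hg\sim hg'$.} Put $\kappa=g'g^{-1}$. By Step~2 we have $\kappa\sim e$, so $\kappa=_le$. As $h$ ranges over a small Peano neighbourhood of $e$, the commutators $h\kappa h^{-1}\kappa^{-1}$ form a small continuum through $e$ in $X_m$. By (U) it is a point at a stage depending only on $l$. By (B) it is a point at stage $m'$. Using Step~2 again,
\[
hg'\sim(h\kappa h^{-1}\kappa^{-1})\,\kappa\,(hg)\sim\kappa\,(hg)\sim hg .
\]

\emph{Step 4: the local group.} Let $N_0$ be a Peano neighbourhood of $e$ in $X_k$ on which all of this holds. Put $H=\Theta(N_0)$, a Peano continuum.

An element of $\mu H$ is $\Theta(g')$ for a sequence $g'$ in $N_0$ whose ultralimit $g$ satisfies $g\sim e$. Then $g^{-1}g'\in\mu X_m$, and Step~2 gives $g'\sim g(g^{-1}g')\sim g^{-1}g'$. Together with (A), this shows
\[
\mu H=\Theta(\mu X_m)=\Theta(\mu X_1).
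\]
By Steps~2 and~3, $\Theta(gh)$ is a function of $\Theta(g)$ and $\Theta(h)$. By compactness this function is continuous. It makes $\mu H$ a group. Hence, near the identity, it takes values in $H$, is associative, and has unique inverses. Inversion has a closed graph, so it is continuous. A neighbourhood of the identity in $H$ is therefore a local group with the stated properties.
\end{proof}

\begin{lemma}\label{lem:liemonad}
There are a Lie group $L$ and an isomorphism $\G\cong\mu L$ such that all the maps $\theta$ are induced by germs into $L$, and some $\theta:X_l\to L$ has a continuous local section through $e$.
\end{lemma}

\begin{proof}
We use three results. A locally compact local group is locally isomorphic to a locally compact group \cite{DG}. Such a group is locally the product of a Lie group and an arbitrarily small compact group \cite{Gl}. If it is locally connected and finite-dimensional, it is a Lie group \cite{MZ}.

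Repeated use of Lemma~\ref{lem:local} gives germs
\[
X_{k_1}\to H_1\to X_{k_2}\to H_2\to\cdots .
\]
Each $H_i\to H_{i+1}$ is a local homomorphism which is surjective on monads.

Let $L'$ be a local Lie quotient of $H_{i+1}$. A small compact factor of $H_i$ maps trivially to $L'$, so the complementary Lie factor maps onto $L'$ by a submersion. Thus $H_i\to L'$ has a local section. As this map factors through $X_{k_{i+1}}$, we get $\dim L'\le D$.

A compact group is the inverse limit of its Lie quotients. Hence $H_{i+1}$ has dimension at most $D$, and it is a local Lie group. The dimensions of these groups do not increase. So the maps $H_i\to H_{i+1}$ are eventually local isomorphisms, which proves the lemma.
\end{proof}

\paragraph*{Charts and models}
We now extract a statement which does not mention the infinite word.

\begin{definition}
A \emph{chart} is a locally injective germ $\Sigma:(L,e)\to S$, with $L$ a Lie group, for which there are germs $A:L\to S$, $B:Z\to S$ and $\beta:(Z,z_0)\to(L,e)$ such that
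\[
A(g)\circ B(z)=\Sigma(g\beta(z))
\]
and $\beta(\mu Z)$ generates $\mu L$. The chart is \emph{stable} if $c\circ\Sigma\circ d$ is locally injective for all $c,d\in S$.

A \emph{model} of a list of germs $F_i:Y_i\to S$ consists of a chart $\Sigma$, pointed germs $\theta_i:Y_i\to L$ and elements $a,b\in S$ such that
\begin{equation}\label{eq:model}
a\circ F_1(y_1)\circ\dots\circ F_n(y_n)\circ b=\Sigma\big(\theta_1(y_1)\cdots\theta_n(y_n)\big).
\end{equation}
\end{definition}

When a chart occurs in a list, we enter it as the pair $A,B$ and afterwards set $z=z_0$. Elements of $S$ are regarded as constant germs.

\begin{lemma}\label{lem:model}
In any model, the germ $\theta_i$ belonging to a chart in the list is a local homomorphism. Every list has a model whose chart is stable.
\end{lemma}

\begin{proof}
Since $A(g)\circ B(z)=A(g\beta(z))\circ B(z_0)$, equation \eqref{eq:model} and local injectivity give $\theta_A(g\beta(z))=\theta_A(g)\theta_B(z)$. Taking $g=e$ shows that $\theta_B=\theta_A\beta$. As $\beta(\mu Z)$ generates $\mu L$, the germ $\theta_A$ is a local homomorphism.

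Given a list, construct its word and apply Lemma~\ref{lem:liemonad}. Let $A:L\to X_l$ be the section. Let $B$ be the inclusion of the continuum provided by (R1) for $X_l$, and put $\beta=\theta B$. For $g\in\mu L$, condition (R1) gives $z,z'$ in the monad with $g\beta(z)=\beta(z')$. So the values of $\beta$ generate $\mu L$.

Multiply $A$ on the left and $B$ on the right by long segments of the word. By Lemma~\ref{lem:group}(iii), the germ $\Sigma=A\circ B(z_0)$ then satisfies the chart identity and \eqref{eq:model}, with $\theta_i=\theta F_i$. It is locally injective because $\theta\Sigma=\mathrm{id}$. Thus models exist.

Suppose that $c\circ\Sigma\circ d$ is not locally injective. A model of $(c,\Sigma,d)$ gives $c'\circ\Sigma\circ d'=\Sigma'\chi$, where $\chi$ is a local homomorphism which is not locally injective. Factor $\chi=\iota p$, where $p:L\to L_1$ is a submersive local homomorphism and $\iota$ is locally injective. Then $\dim L_1<\dim L$.

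The germ $\Sigma'\iota$ is a chart, with data $c'\circ As$, $B\circ d'$ and $p\beta$, where $s$ is a local section of $p$. It gives a model of the original list, with germs $p\theta_i$. After finitely many such steps the chart is stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
Charts have dimension at most $D$. Fix a stable chart $\Sigma:L\to S$ of the greatest possible dimension, with $L$ simply connected.

Consider a model with stable chart $\Sigma'$ of a list containing $\Sigma$. The local homomorphism belonging to any copy of $\Sigma$ is locally injective, by stability of $\Sigma$. By maximality it is a local isomorphism. In particular, for each germ $F:(Y,y_0)\to S$ we can normalize a model of $(\Sigma,F)$ to read
\begin{equation}\label{eq:lambda}
a\circ\Sigma(g)\circ F(y)\circ b=\Sigma'\big(g\lambda(y)\big).
\end{equation}
By Lemma~\ref{lem:null} and stability of $\Sigma'$, the germ $\lambda=\lambda_{F,y_0}$ is the \emph{unique} pointed germ into $L$ for which
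\[
y\longmapsto\Sigma\big(\lambda(y)^{-1}\big)\circ F(y)
\]
is null. So it does not depend on the model, and it is natural under reparametrizations of $F$. Moreover $\lambda_{F\circ c}=\lambda_F$ for $c\in S$, and $\lambda_F=e$ exactly when $F$ is null.

For $y_1$ near $y_0$, put $g=\lambda(y_1)\lambda(y)^{-1}$ in \eqref{eq:lambda}. The right side becomes constant, so
\[
\lambda_{F,y_1}(y)=\lambda_{F,y_0}(y)\,\lambda_{F,y_0}(y_1)^{-1}\qquad\text{for $y$ near $y_1$.}
\]
Thus the germs $\lambda$ glue up to right translations. Continue them along paths. Gluing over a square shows that the result is invariant under homotopies with fixed ends. As $S$ is simply connected, we obtain $\psi:S\to L$ such that
\[
\psi(F(y))=\lambda_{F,y_0}(y)\,\psi(F(y_0))
\]
near $y_0$, for every germ $F$. In particular $\psi$ is continuous.

Since $\lambda_{F\circ c}=\lambda_F$, the element $\varphi(c)=\psi(x)^{-1}\psi(x\circ c)$ does not depend on $x$. It is continuous in $c$, and associativity gives (a).

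Fix $x$. Up to translations, the germ $\varphi F$ equals $\lambda_{x\circ F}$. A stable model of $(\Sigma,x,\Sigma)$ shows that $\lambda_{x\circ\Sigma}$ is a local isomorphism, which gives (b). Finally, the germ $\varphi F$ is constant exactly when $F$ is null. Together with Lemma~\ref{lem:null}, this gives (c).
\end{proof}

\section{On the image of the semigroup}\label{sec:cell}

The group $L$ need not have the homotopy type of $S$. For example, the totally positive matrices form a contractible open subsemigroup of $SL_3(\R)$. In this section we find the right subgroup of $L$.

For $g\in L$ write $\fr l=\fr u^-\oplus\fr z\oplus\fr u^+$, according as the eigenvalues of $\Ad g$ have modulus less than, equal to, or greater than $1$. Let $U^-,Z,U^+$ be the corresponding analytic subgroups. Put $P=ZU^+$ and $P^-=U^-Z$, with Lie algebras $\fr p$ and $\fr p^-$. From now on, powers in $S$ refer to the product $\circ$.

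\begin{theorem}\label{thm:cell}
Let $\varphi:S\to L$ be as in Theorem~\ref{thm:lie}. There is $h\in S$ such that $g=\varphi(h)$ has the following properties.
\begin{enumerate}[(a)]
\item The groups $U^\pm$ are contractible, and multiplication maps $U^-\times Z\times U^+$ diffeomorphically onto an open set $\Omega\subset L$. Every element of $\Omega$ commuting with $g$ lies in $Z$.
\item $\varphi(S)\subset\Omega$. In particular $g\in Z$.
\item Let $Y$ be a finite complex, $f:Y\to S$ a map, and $\omega_t:Y\to\Omega$ a homotopy starting at $\varphi f$. For all large $n$ there is a homotopy $f_t$ starting at $h^n\circ f\circ h^n$, with $\varphi f_t=g^n\omega_tg^n$, which is stationary wherever $\omega_t$ is.
\end{enumerate}
\end{theorem}

\paragraph*{The choice of $h$}
Let $\mathcal U\subset L$ be the open set of points near which $\varphi$ has a continuous section. It is a nonempty ideal of the semigroup $\varphi(S)$. Let $q:L\to G$ be the projection onto the adjoint group of $\fr l/\operatorname{rad}\fr l$.

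The open semigroup $q(\mathcal U)$ contains a semisimple element. Perturb its elliptic part to one of finite order and take a power. This gives $\exp H\in q(\mathcal U)$ with $\operatorname{ad}H$ diagonalizable over $\R$. Among all such $H$, choose one whose centralizer has the greatest dimension. Choose $g\in\mathcal U$ with $q(g)=\exp H$, and a section $s$ of $\varphi$ near $g$. Put $h=s(g)$.

Let $0=\fr l_0\subset\dots\subset\fr l_m=\fr l$ be ideals with irreducible quotients. On an irreducible $L$-module the radical acts centrally, and so does the centre of a Levi subgroup. Hence $\ker q$ acts through the commutant, which is a division algebra. The lift of $H$ to a Levi subalgebra acts diagonalizably. Consequently:
\begin{enumerate}
\item[($*$)] On each $\fr l_i/\fr l_{i-1}$, the operator $\Ad g$ is semisimple and commutes with $\Ad x$ whenever $q(x)$ centralizes $H$.
\end{enumerate}

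\begin{lemma}\label{lem:path}
Let $Y$ be a finite complex and $c_t:Y\to P$ a homotopy with $c_0=e$. For all large $n$ there is a homotopy $x_t:Y\to S$ with $x_0=h^n$ and $\varphi x_t=c_tg^n$, stationary wherever $c_t$ is. The same holds for $P^-$, with $\varphi x_t=g^nc_t$.
\end{lemma}

\begin{proof}
Put $\fr p_i=\fr p\cap\fr l_i$, and let $P_i$ be the corresponding normal analytic subgroup of $P$. We use induction on $i$, assuming that $c_t$ takes values in $P_i$. It suffices to find one $n$, since factors $h$ can be appended. The case $i=0$ is trivial.

For large $n$ write $c_{t(k-1)/n}^{-1}c_{tk/n}=\exp\xi_k$ for $1\le k\le n$, with $\xi_k\in\fr p_i$ uniformly small. Let $\pr$ be the projection of $\fr p_i$ along $\fr p_{i-1}$ onto a complement. By ($*$), the negative powers of $\Ad g$ are bounded on $\fr p_i/\fr p_{i-1}$. So the elements
\[
\epsilon_k=\exp\big(\pr\Ad(g^{1-k})\xi_k\big)
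\]
are uniformly close to $e$, and $x'_t=s(\epsilon_1g)\circ\dots\circ s(\epsilon_ng)$ is defined. We have $\varphi x'_t=c'_tg^n$ with $c'_t\in c_tP_{i-1}$.

Apply the inductive hypothesis to $g^{-n}c_t'^{-1}c_tg^n$, obtaining $x''_t$. Then $x'_t\circ x''_t$ is the required homotopy. The case of $P^-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cell}]
(a) The operator $\Ad g-1$ is invertible on $\fr u^\pm$. So the conjugates of the elements $g\exp\zeta$, with $\zeta\in\fr z$ small, fill a neighbourhood of $g$, and some $g\exp\zeta$ is regular. Its generalized fixed space is a Cartan subalgebra contained in $\fr z$. It follows that $\fr z$ and $\fr p$ are self-normalizing \cite{Bou}.

Elements of $\fr u^\pm$ are ad-nilpotent, and $U^\pm=\exp\fr u^\pm$. If $\xi\in\fr u^-$ and $\exp\xi\in P$, then $\xi$ normalizes $\fr p$, so $\xi=0$. Likewise, $\xi\in\fr u^+$ and $\exp\xi\in Z$ force $\xi=0$. Thus $U^\pm$ are contractible and the product map is injective. It is clearly a local diffeomorphism. The last assertion holds because $\Ad g$ fixes no nonzero vector in $\fr u^\pm$.

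(b) Choose a Cartan subspace $\fr a\ni H$ and positive restricted roots making $H$ dominant. Let $W$ be the Weyl group, $W_H$ the stabilizer of $H$, and $N^\pm\subset G$ the associated unipotent subgroups; see \cite{Kn}. The image $W'$ of $q(\mathcal U)\cap N_G(\fr a)$ in $W$ is a nonempty subsemigroup, hence a subgroup.

Each element of $W_H$ has a representative in $q(Z)$. Lemma~\ref{lem:path} gives $zg^n\in\mathcal U$ for $z\in Z$ and large $n$. Hence $W_H\subset W'$.

For the reverse inclusion, choose for each $\nu\in W'$ representatives $m_\nu,m'_\nu\in q(\mathcal U)$ of $\nu$ and $\nu^{-1}$. Then
\[
\prod_{\nu\in W'}m_\nu\exp(nH)m'_\nu=m_0\exp(nH'+H_0),\qquad H'=\sum_{\nu\in W'}\nu H .
\]
Here $H_0\in\fr a$ does not depend on $n$, and $m_0$ lies in the compact factor of $Z_G(\fr a)$. For large $n$ the element $\exp(nH-H_0)=\exp(H-H_0/n)^n$ lies in $q(\mathcal U)$. Using it in the factor $\nu=1$ removes $H_0$. Now perturb $m_0$ to an element of finite order and take a power. We get $\exp(n'H')\in q(\mathcal U)$ for some $n'>0$.

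Since $W_H$ fixes $H'$, every root vanishing on $H$ vanishes on $H'$. By the choice of $H$, no other root vanishes on $H'$. Stabilizers in $W$ are generated by reflections, so $W'\subset W_{H'}=W_H$.

Let $x\in\varphi(S)$, and write its Bruhat decomposition as $q(x)\in N^-mN^+$ with $m\in N_G(\fr a)$. We have $N^-\subset q(P^-)$ and $N^+\subset q(P)$. Lemma~\ref{lem:path} therefore gives $\exp(nH)\,m\exp(nH)\in q(\mathcal U)$ for large $n$. Thus $m$ represents an element of $W_H$, and
\[
\varphi(S)\subset U^-\,q^{-1}\big(Z_G(H)\big)\,U^+ .
\]

The group $U^-\times P$ acts on the right-hand set by left and right multiplication. If $q(x)$ centralizes $H$, then $\Ad(x^{-1})\fr u^-+\fr p=\fr l$ by ($*$). So all orbits are open, and the connected set $\varphi(S)$ lies in the orbit $U^-gP=g\Omega$. This orbit contains $g^2$. Hence $g\in\Omega$, so $g\in Z$ and $g\Omega=\Omega$.

(c) Write $\omega_t=u_tp_t$ with $u_t\in U^-$ and $p_t\in P$. Apply Lemma~\ref{lem:path} to $u_tu_0^{-1}$ and to $p_0^{-1}p_t$, obtaining $x^-_t$ and $x^+_t$. Put $f_t=x_t^-\circ f\circ x_t^+$.
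\end{proof}

\section{On the homotopy type of a monoid}\label{sec:main}

\paragraph*{The main result}

\begin{theorem}\label{thm:main}
Let $M$ be a connected finite-dimensional topological monoid. There are finite covering homomorphisms $G_1\to G_2\to\cdots$ of compact connected Lie groups such that $BM$ is weakly equivalent to the mapping telescope of $BG_1\to BG_2\to\cdots$. If $\pi_1M$ is finitely generated, then $M$ is equivalent to a compact connected Lie group.
\end{theorem}

\begin{proof}
Let $S$ be the universal covering monoid of $M$. The group $\pi=\pi_1M$ is a central subgroup of its units. It acts freely on $S$, and $M=S/\pi$. Apply Theorems~\ref{thm:lie} and~\ref{thm:cell}.

As $S$ is path connected and has an identity, every translation of $S$ is homotopic to the identity map. In particular, $x\mapsto xw$ induces an equivalence $(S,\circ)/\pi\to M$.

\emph{Step 1: $\varphi:S\to\Omega$ induces isomorphisms on $\pi_i$ for $i\ge2$.} Both spaces are simple, so we may use free homotopies. Suppose that a sphere in $S$ is null-homotopic in $\Omega$. By Theorem~\ref{thm:cell}(c) it is homotopic to a sphere $f$ in a fibre of $\varphi$. By Theorem~\ref{thm:lie}(c), some $a\circ f\circ b$ is constant. So $f$ is null-homotopic.

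Conversely, regard a sphere in $\Omega$ as a homotopy between constant maps of $S^{i-1}$, and lift it. We get a disc $f:D^i\to S$ with boundary in one fibre, such that $\varphi f$ represents the given class. The boundary is connected, so some $a\circ f\circ b$ is constant on it and defines a sphere in $S$. Move $a$ and $b$ to $h$ along paths. Since $\varphi(S)\subset\Omega$ and $g\in Z$, this shows that the image of this sphere represents the given class.

It follows that $S\to\Omega\to Z$ lifts to a weak equivalence $\tilde\varphi:S\to\tilde Z$, where $\tilde Z$ is the universal covering group of $Z$.

\emph{Step 2: the fundamental group.} For $\gamma\in\pi$ we have $\varphi(\gamma x)\varphi(y)=\varphi(x)\varphi(\gamma y)$. Hence
\[
\chi(\gamma):=\varphi(x)^{-1}\varphi(\gamma x)=\varphi(\gamma y)\varphi(y)^{-1}
\]
does not depend on $x$ and $y$. It commutes with $\varphi(S)$, which has interior, so it is central in $L$. The element $\chi(\gamma)g\in\Omega$ commutes with $g$, so $\chi(\gamma)\in Z$. Therefore $\tilde\varphi(\gamma x)=\tilde\chi(\gamma)\tilde\varphi(x)$ for a homomorphism $\tilde\chi$ from $\pi$ to the centre of $\tilde Z$.

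This homomorphism is injective. Indeed, if $\tilde\chi(\gamma)=e$, then a path from $h$ to $\gamma h$ maps to a contractible loop in $\Omega$. By Theorem~\ref{thm:cell}(c), some $x$ is joined to $\gamma x$ by a path in a fibre. Collapsing that path gives $a\circ x\circ b=\gamma(a\circ x\circ b)$, so $\gamma=1$.

\emph{Step 3: making $\tilde\varphi$ multiplicative.} The set $R=\varphi^{-1}(Z)$ is a $\pi$-invariant subsemigroup of $(S,\circ)$ containing $h$. Apply Theorem~\ref{thm:cell}(c) to the deformation retraction of $\Omega$ onto $Z$. It shows that for each $f:(D^i,\partial D^i)\to(S,R)$ and all large $n$, the disc $h^n\circ f\circ h^n$ can be deformed into $R$ with its boundary fixed.

For a path from $h$ to $h^2$, this gives $n$ such that $h^n$ and $h^{n+1}$ are joined in $R$. Put $\tau(x)=h^n\circ x\circ h^n$. All positive iterates of $\tau$ are homotopic as maps of the pair $(S,R)$. So $\tau$ itself annihilates all relative homotopy sets of this pair.

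Let $\hat R$ be the homotopy limit of the tower $R\xleftarrow{\tau}R\xleftarrow{\tau}\cdots$. Its points are sequences $x_k\in R$, $k\ge0$, together with paths from $x_k$ to $\tau x_{k+1}$. Give the $k$th copy of $R$ the product $x\circ h^{2nk}\circ y$, read as $x\circ y$ for $k=0$. Each $\tau$ is then a homomorphism. Thus $\hat R$ is a topological semigroup with a central free action of $\pi$, and $x_0:\hat R\to R$ is an equivariant homomorphism.

The composite $\hat R\to S$ is a weak equivalence. To see this, compare with the tower $S\xleftarrow{\tau}S\xleftarrow{\tau}\cdots$, whose maps are homotopy equivalences. The homotopy fibres of $R\to S$ form a tower in which every transition map makes all spheres, including $0$-spheres, null-homotopic. Its homotopy limit is weakly contractible by the Milnor exact sequence \cite[Ch.~IX]{BK}.

The weak equivalence $\hat R\to S\to\tilde Z$ lifts a homomorphism into $Z$. As $\hat R$ is path connected, it is multiplicative up to a constant central factor. Multiplying by that factor, we make it a homomorphism.

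\emph{Step 4: conclusion.} Let $E$ be a contractible abelian topological group containing $\pi$ as a discrete subgroup, for instance the realization of the simplicial group $\pi^{\bullet+1}$. With diagonal actions of $\pi$, we have equivalences
\[
M\longleftarrow(S,\circ)/\pi\longleftarrow(\hat R\times E)/\pi\longrightarrow(\tilde Z\times E)/\pi .
\]
In a connected Lie group, the analytic subgroup of a maximal compactly embedded subalgebra is closed, contains the centre, and is a deformation retract \cite[Ch.~14]{HN}. In $\tilde Z$ it has the form $K\times\R^m$, with $K$ compact and simply connected. Hence $M$ is equivalent to $(K\times E)/\pi$, where $\pi$ acts on $K$ through a homomorphism $\kappa$ into the finite centre of $K$.

By Step~2, $\ker\kappa$ embeds in $\R^m$, so it is torsion-free. If it contains $\mathbb Z^d$, then $M$ has a covering space weakly equivalent to $K\times(S^1)^d$, and so $d\le\dim M$. Thus $\pi$ is countable and of finite rank.

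Write $\pi$ as an increasing union of finitely generated subgroups $\pi^{(n)}$ of full rank, and put
\[
G_n=\big(K\times(\pi\otimes\R)\big)/\pi^{(n)} .
\]
Since $\kappa$ is injective on torsion, $\pi^{(n)}$ embeds as a discrete, central, cocompact subgroup. So $G_n$ is a compact connected Lie group, and $G_n\to G_{n+1}$ is a finite covering. The equivalences
\[
(K\times E)/\pi^{(n)}\longleftarrow\big(K\times E\times(\pi\otimes\R)\big)/\pi^{(n)}\longrightarrow G_n
\]
are natural in $n$. The telescope of the classifying spaces on the left maps to $B((K\times E)/\pi)$ by an isomorphism on all homotopy groups. This proves the first assertion. For the second, take $\pi^{(n)}=\pi$.
\end{proof}

\paragraph*{Realization on manifolds}
Theorem~\ref{thm:main} cannot be sharpened.

\begin{theorem}\label{thm:real}
For every sequence $G_1\to G_2\to\cdots$ of finite covering homomorphisms of compact connected Lie groups, there is a topological monoid $M$ on a connected manifold without boundary such that $BM$ is weakly equivalent to the telescope of the $BG_n$.
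\end{theorem}

\begin{proof}
Let $T$ be the mapping telescope of the groups. To multiply two points, push the lower one to the level of the higher one and multiply there. This makes $T$ a topological monoid. Its initial segments map to the $G_n$ by compatible equivalences, so $BT$ has the required type. It remains to thicken $T$.

Embed the locally finite polyhedron $T$ as a closed subpolyhedron of $\R^d$, with $d$ large. An open regular neighbourhood $M$ is the open mapping cylinder of a proper surjection $\rho:N\to T$, where $N$ is a $(d-1)$-manifold. We may assume that $\rho^{-1}(1)$ contains a closed $(d-1)$-disc. Indeed, we can precompose $\rho$ with a map shrinking a small disc to a point of $\rho^{-1}(1)$. That map is the limit of an isotopy, so the homeomorphism type of the cylinder does not change.

Scaling the cylinder coordinate gives an action $h_t$ of $([0,\infty),\cdot)$ on $M$, in which $h_0$ is the retraction onto $T$. Identify the cone over the disc, compatibly with scaling, with the half-space $Q=[0,\infty)\times\R^{d-1}$. Give $Q$ the product
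\[
(a,v)(a',v')=(aa',\,av'+a'v).
\]
Let $\alpha:M\to[0,\infty)$ equal $a$ on $Q$ and $0$ elsewhere, and put $I=\alpha^{-1}(0)$. Extend the product of $Q$ by
\[
xy=yx=h_{\alpha(x)}(y)\quad(x\in Q,\ y\in I),\qquad xy=h_0(x)h_0(y)\quad(x,y\in I),
\]
where the last product is taken in $T$.

These formulas are given on closed sets and agree on overlaps, so the product is continuous. It is associative because $\alpha$ is multiplicative on $Q$, $h_0h_t=h_0$, and $h_t$ fixes $T$. Its identity is $(1,0)\in Q$. Finally, $h_0:M\to T$ is a homomorphism and a homotopy equivalence.
\end{proof}

\begin{example}
The squaring maps $S^1\to S^1\to\cdots$ give a monoid on a manifold of homotopy type $K(\mathbb Z[\frac12],1)$. So finite generation is needed in the last assertion of Theorem~\ref{thm:main}.
\end{example}

\begin{corollary}\label{cor:loop}
Let $B$ be a simply connected space whose loop space is homotopy equivalent to a finite complex. Then $B$ is weakly equivalent to the classifying space of a connected finite-dimensional monoid if and only if it is weakly equivalent to that of a compact connected Lie group.
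\end{corollary}

\begin{proof}
If $B\simeq BM$, then $\pi_1M\cong\pi_2B$ is finitely generated, and Theorem~\ref{thm:main} applies. The converse is clear.
\end{proof}

In particular, only the standard loop structure on $S^3$ comes from a finite-dimensional monoid. No finite-dimensional space homotopy equivalent to the Hilton--Roitberg manifold, or to the example of \cite{ABGP}, admits a continuous associative multiplication with identity.

\end{document}
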